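\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\K{\mathbb{K}}
\def\O{\mathcal{O}}
\def\E{\mathcal{E}}
\def\J{\mathcal{J}}
\def\HH{\mathcal{H}}
\def\BB{\mathbf{B}}
\def\MM{\mathbf{M}}
\def\ord{\mathrm{ord}}
\def\mult{\mathrm{mult}}
\def\ge{\geqslant}
\def\le{\leqslant}

\title{Non-rationality of products\\ of double spaces and projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the products $X\times\P^k$, where $X$ is a double cover of $\P^n$ branched over an arbitrary smooth hypersurface of degree $2n$. For every $k$ and all sufficiently large~$n$, we describe the Mori fibre spaces birational to $X\times\P^k$, and deduce that this variety is not rational. As applications, we find the group of its birational selfmaps, and we show that the factor $\P^k$ can be cancelled.
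\end{abstract}

\maketitle

All varieties are normal and projective unless we say otherwise. The total space of a Mori fibre space is always terminal and $\Q$-factorial.

\section{Introduction}
\label{section:intro}

A complex variety $X$ is called stably rational if $X\times\P^k$ is rational for some $k$. This property is strictly weaker than rationality.

\begin{example}[{\cite{BCSS}}]
There is a non-rational threefold $X$ such that $X\times\P^3$ is rational.
\end{example}

Two of the main tools for proving non-rationality have complementary strengths. The Noether--Fano method can treat every smooth member of a family, but in its classical form it gives no information about $X\times\P^k$. The degeneration method treats all $k$ at once, but only for those members that have a suitable degeneration. This is well illustrated by \emph{double spaces}. By a double space we mean a double cover $X\to\P^n$ branched over a smooth hypersurface of degree $2n$, where $n\ge 3$. It is a smooth Fano variety of index one.

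\begin{theorem}[{\cite{Is80}, \cite{Pu89}}]
\label{theorem:rigid}
Every double space is birationally superrigid. In particular, it is not rational.
\end{theorem}

The ideas of Koll\'ar, Voisin, Colliot-Th\'el\`ene, Pirutka and Totaro (see \cite{CTP}, \cite{To16}) led to the following

\begin{theorem}[{\cite{Ok19}}]
\label{theorem:very-general}
A very general double space is not stably rational.
\end{theorem}

Theorem~\ref{theorem:very-general} says nothing about a countable union of subfamilies. In general such exceptions do occur: there are smooth families with a stably irrational very general member and a dense set of rational members \cite{HPT}. So it is natural to ask the following

\begin{question}
\label{question:main}
Can $X\times\P^k$ be rational for some double space $X$?
\end{question}

Our goal is to answer it when the dimension of $X$ is large compared to $k$.

\begin{theorem}
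\label{theorem:non-rational}
For every $k$ there is a number $n(k)$ such that $X\times\P^k$ is not rational for every double space $X$ of dimension $n\ge n(k)$.
\end{theorem}

We stress that there is no generality assumption. As far as we know, no result of this kind was available for any $k\ge 2$.

Theorem~\ref{theorem:non-rational} comes from a stable version of Theorem~\ref{theorem:rigid}. Let us call a dominant rational map a \emph{rationally connected fibration} if its general fibre is irreducible and rationally connected.

\begin{theorem}
\label{theorem:main}
For every $k$ there is a number $n(k)$ with the following property. Let $X$ be a double space of dimension $n\ge n(k)$, let $V\to S$ be a Mori fibre space with $\dim V\le n+k$, and let $f\colon V\dasharrow X$ be a rationally connected fibration. Then
\begin{itemize}
\item[$(\mathbf{I})$] either $f$ factors through $S$,
\item[$(\mathbf{II})$] or $f$ identifies the generic fibre of $V\to S$ with $X_{\C(S)}$.
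\end{itemize}
\end{theorem}

In the next two corollaries, $X$ is a double space of dimension $n\ge n(k)$.

\begin{corollary}
\label{corollary:fibrations}
Let $f\colon V\dasharrow X$ and $V\dasharrow Q$ be rationally connected fibrations, where $\dim V\le n+k$. Then either $f$ factors through $Q$, or the map $V\dasharrow X\times Q$ is a rationally connected fibration. Moreover, the variety $V$ is not rational.
\end{corollary}

\begin{corollary}
\label{corollary:cancellation}
If $X\times\P^k$ is birational to $Y\times\P^k$ for some variety $Y$, then $Y$ is birational to $X$. One has
$$
\mathrm{Bir}\big(X\times\P^k\big)\cong\mathrm{Cr}_k\big(\C(X)\big)\rtimes\mathrm{Aut}(X).
$$
\end{corollary}

\begin{remark}
We do not prove that every double space is stably irrational, since $n(k)$ depends on $k$. We also have no explicit value for $n(k)$, because we use the boundedness theorems of Birkar \cite{Bi21}, \cite{Bi23}.
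\end{remark}

Let us outline the proof of Theorem~\ref{theorem:main}. The Sarkisov program reduces it to the study of varieties $Z$ of Fano type with a rationally connected fibration $Z\dasharrow X$. Suppose that the Galois involution $\sigma$ of the cover $X\to\P^n$ lifts to $Z$. The branch divisor has degree $2n$, so the anticanonical class of $Z/\sigma$ exceeds $n$ hyperplanes. This is a very strong condition, and it quickly gives one of the cases $(\mathbf{I})$ and $(\mathbf{II})$. Thus the real task is to lift $\sigma$.

The guiding principle is that an object on $X$ of degree small compared to $n$ must come from $\P^n$. This is obvious for divisors. We prove a version of it for sheaves by extending the tautological isomorphism between $\E$ and $\sigma^*\E$ from the ramification divisor to $X$. Applied to direct images of anticanonical sheaves, this lifts $\sigma$ to a birational involution of $Z$.

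Here we meet two problems. First, we need the lift to be biregular, and the natural boundaries on $Z$ are not $\sigma$-invariant. We solve this by comparing a boundary with a multiplier ideal of a large multiple of its norm. Second, the map $Z\dasharrow X$ may contract divisors in the degenerate fibres of a fibration of type $(\mathbf{II})$. For varieties with global log canonical threshold $1$ this is excluded by the argument of Pukhlikov \cite{Pu05}, but the threshold of a special double space is smaller. We show that it is close to $1$, and that a contracted divisor then forces a large twisting of the fibration, which is impossible for a variety of Fano type.

To estimate the thresholds, we multiply a non-canonical boundary by a constant and apply Nadel vanishing to the multiplier ideal of the result. This technique was used by Cheltsov and Shramov for threefolds with a group action \cite{ChSh}. Its higher-dimensional form, in which the colength of the ideal is compared with the number of sections, is due to Zhuang \cite{Zh20}.

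The plan of the paper is as follows. Section~\ref{section:preliminaries} contains the general results that we need. In Section~\ref{section:divisors} we study divisors on double spaces, and in Section~\ref{section:sheaves} we study sheaves and Fano fibrations over them. In Section~\ref{section:involution} we lift the involution. In Section~\ref{section:constant} we deal with fibrations of type $(\mathbf{II})$. In Section~\ref{section:proof} we prove Theorem~\ref{theorem:main} and its consequences.

\section{Preliminaries}
\label{section:preliminaries}

We work over the function field $\K$ of a complex variety. Class groups and $\Q$-factoriality refer to $\K$, and the Minimal Model Program over $\K$ is the relative one of \cite{BCHM}. We write $a(P,V,\Delta)$ for the log discrepancy of a divisor $P$ over $V$. Let $V\dasharrow S$ be a dominant map. We say that $P$ is \emph{horizontal} if $\ord_P$ is trivial on $\K(S)$. Otherwise its restriction is $e(P)\,\ord_D$ for a divisor $D$ over $S$, and we say that $P$ \emph{lies over} $D$ with multiplicity $e(P)$.

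Fix an integer $k$ and a rational number $0<\delta<1$. A number is called \emph{bounded} if its absolute value is bounded in terms of $k$ and $\delta$ alone. A variety or a rational map is called bounded if it is given by equations of bounded degree in a projective space of bounded dimension. By Noetherian induction, boundedness is inherited by normalizations, irreducible components, exceptional loci, loci of critical values and Stein factorizations, and bounded objects have bounded log resolutions.

\begin{theorem}[{\cite[Theorems~1.1 and~1.8, Corollary~1.2]{Bi21}}]
\label{theorem:BAB}
Let $(G,\Delta)$ be a $\delta$-log canonical pair of bounded dimension over an algebraically closed field of characteristic zero, such that $\Delta$ is big and $K_G+\Delta\sim_{\Q}0$. Then $G$ is bounded. If $G$ is a Fano variety, then there are bounded positive integers $m$ and $1/\epsilon$ such that $-mK_G$ is very ample, and $(G,\Delta+\epsilon M)$ is Kawamata log terminal for every effective $M\sim_{\Q}-K_G$.
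\end{theorem}

Let $g\colon V\to S$ be a contraction. Let $\Delta$ be a $\Q$-divisor that is effective and Kawamata log terminal on the generic fibre, such that $K_V+\Delta\sim_{\Q}g^*L$. On a birational model $S'\to S$, the \emph{discriminant} $\BB$ is the divisor whose coefficients are given by
$$
1-\BB_D=\min\big\{a(P,V,\Delta)/e(P)\ \big\vert\ P\text{ lies over }D\big\}.
$$
The \emph{moduli part} $\MM$ is defined by $L\vert_{S'}\sim_{\Q}K_{S'}+\BB+\MM$.

\begin{theorem}[{\cite{Am04}, \cite[Theorem~1.1]{Bi23}}]
\label{theorem:adjunction}
The divisor $\MM$ is nef and compatible with pull-backs on all sufficiently high models. In particular, it is pseudoeffective on every model. If $\Delta$ is effective and $S$ is $\Q$-factorial, then $\BB$ is effective on $S$, and $1-\BB_D\le a(D,S)$ for all~$D$. If, in addition, the pair $(V,\Delta)$ is $\delta$-log canonical, $-K_V$ is big over $S$, and $\dim V-\dim S\le k$, then the numbers $1/(1-\BB_D)$ are bounded.
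\end{theorem}

Note that the last assertion does not involve the dimension of $S$.

A torsion free sheaf $\E$ on a smooth variety $T$ is \emph{weakly positive} if for every ample divisor $A$ and every $a>0$ there is $b>0$ such that $(\mathrm{Sym}^{ab}\E)^{\vee\vee}(bA)$ is generically generated by global sections. Tensor and exterior products of such sheaves are weakly positive. Their restrictions to general members of covering families of curves are nef, provided that these curves avoid any given subset of codimension two.

\begin{theorem}[{cf. \cite[Theorem~D]{DM19}}]
\label{theorem:weak-positivity}
Let $T^{\circ}\subset T$ be an open subset whose complement has codimension at least two, and let $g\colon V\to T^{\circ}$ be a surjective projective morphism. Let $\Delta$ be an effective $\Q$-divisor such that $K_V+\Delta$ is $\Q$-Cartier and the pair is Kawamata log terminal on the generic fibre. Let $L$ be a Weil divisor that is Cartier on the generic fibre, and suppose that $L\sim_{\Q}q(K_{V/T}+\Delta)$ for a positive integer $q$. Then the reflexive extension of $g_*\O_V(L)$ is weakly positive.
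\end{theorem}

\begin{proof}
The quoted theorem covers log smooth log canonical pairs with connected fibres. To reduce to this case, pass to a log resolution of a compactification. Move every coefficient of the crepant boundary into $[0,1)$ so that the corresponding modification of the pull-back of $L$ is integral. We can do this without increasing non-exceptional coefficients and without decreasing horizontal ones. This replaces $g_*\O_V(L)$ by a subsheaf of the same rank. To treat disconnected fibres, use the Stein factorization $\nu$. If $\E$ is weakly positive, then so is $\nu_*(\E\otimes\omega_{\nu})$, since its pull-back to the Galois closure contains the direct sum of the conjugates of $\E$.
\end{proof}

We call a sheaf on $T$ \emph{adjoint} if it has the form $p_*(\O_P(K_{P/T}+L)\otimes\J(\Phi))$. Here $p\colon P\to T$ is a surjective morphism from a smooth variety, $\Phi$ is an effective $\Q$-divisor, $\J(\Phi)$ is its multiplier ideal, and $L$ is a divisor such that $L-\Phi$ is semiample. An adjoint sheaf $J$ is weakly positive by Theorem~\ref{theorem:weak-positivity}. By \cite[Theorem~10.19]{Ko95}, for every ample divisor $A$ and every $i>0$ one has
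\begin{equation}
\label{equation:vanishing}
H^i\big(T,J(K_T+A)\big)=0.
\end{equation}

\begin{lemma}
\label{lemma:adjoint}
If $\E$ is reflexive and weakly positive and $A$ is ample, then $\E\otimes\det\E\otimes\O_T(A)$ contains an adjoint subsheaf of the same rank.
\end{lemma}

\begin{proof}
Let $\rho$ be the rank of $\E$, let $P$ be a resolution of the main component of $\P(\E)$, and let $\xi$ be the tautological class. There is a divisor $E$, lying over a subset of codimension at least two, such that a multiple of $L=(\rho+1)\xi+p^*A+E$ has no base points on the generic fibre. Take a general effective $\Phi\sim_{\Q}L$, and note that $K_{P/T}+L=\xi+p^*(\det\E+A)$ over the points of codimension one.
\end{proof}

\begin{definition}
A \emph{$\delta$-pair} is a $\Q$-factorial terminal pair $(Z,\Delta)$ such that $\Delta$ is big, its coefficients do not exceed $1-\delta$, and $K_Z+\Delta\sim_{\Q}0$.
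\end{definition}

For a $\delta$-pair, a divisor $P$ over $Z$ is a divisor on $Z$ if and only if $a(P,Z,\Delta)\le 1$. The variety $Z$ is of Fano type, so every birational contraction of $Z$ becomes a morphism after a small modification, which is again a $\delta$-pair. Since $\Delta$ is big, we can perturb it so that it contains any given divisor, at the cost of replacing $\delta$ by $\delta/2$.

\begin{lemma}
\label{lemma:base}
Let $(Z,\Delta)$ be a $\delta$-pair, let $Z\to V$ be a birational morphism, and let $V\to S$ be a Mori fibre space with fibres of dimension at most $k$. Then there is a $\delta'$-pair $(Z_S,\Delta_S)$ with a birational morphism $Z_S\to S$, where $1/\delta'$ is bounded, such that every non-horizontal prime divisor on $Z$ lies over a divisor on $Z_S$ with bounded multiplicity.
\end{lemma}

\begin{proof}
Since $\Delta$ is big, there is a $\delta/2$-log canonical pair $(Z,\Delta')$ such that $-(K_Z+\Delta')$ is the pull-back of a small ample $\Q$-divisor on $S$. Apply Theorem~\ref{theorem:adjunction} to it, and use a half of this ample divisor to replace the moduli part by a general effective divisor. We get a $\delta'$-log canonical pair $(S,\Delta_S')$ such that $-(K_S+\Delta_S')$ is ample and
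$$
e(P)\,a(D,S,\Delta_S')\le a(P,Z,\Delta')
$$
whenever $P$ lies over $D$. Let $Z_S$ be a $\Q$-factorial terminalization of this pair, and add to its boundary a general $\Q$-divisor equivalent to the pull-back of $-(K_S+\Delta_S')$.
\end{proof}

\section{Divisors on double spaces}
\label{section:divisors}

From now on $\pi\colon X\to\P^n$ is a double space given by $y^2=\beta(x_0,\ldots,x_n)$, and \emph{$n$ is assumed to be larger than a suitable bounded number}. Let $B\subset\P^n$ be the branch divisor, let $R\cong B$ be the ramification divisor, and let $\sigma$ be the Galois involution. Put $H=\pi^*\O(1)$. Then $H$ generates $\mathrm{Pic}(X)$, and we have $-K_X\sim H$ and $R\sim nH$. We say that a cycle of codimension $i\le 2$ has degree $d$ if it is numerically equivalent to $dH^i$. Every effective integral divisor of degree less than $n$ is a pull-back from $\P^n$.

\begin{lemma}
\label{lemma:multiplicity}
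An effective cycle on $X$ of codimension $i\in\{1,2\}$ and degree $d$ has multiplicity at most $d$ outside a closed subset of dimension at most $i$.
\end{lemma}

\begin{proof}
On the smooth hypersurface $R$, an effective cycle of class $dH^i$ has multiplicity at most $d$ along every subvariety of dimension at least $i$ by \cite[Proposition~5]{Pu02}. This settles the components contained in $R$. For the other components, intersect with $R$, and note that a subvariety of dimension $i+1$ meets $R$ in dimension at least $i$.
\end{proof}

\begin{lemma}
\label{lemma:gap}
Let $D$ be an effective $\Q$-divisor on $X$ of degree $1$ with coefficients at most $1-\delta$. Then $(X,(1+\delta/8)D)$ is log canonical outside a closed subset of dimension at most $2$.
\end{lemma}

\begin{proof}
In this proof we disregard subsets of dimension at most $2$. Let $G=\{g=0\}$ be a prime divisor of degree $m\ge n$. We claim that the log canonical threshold of $G/m$ is at least $4/3$. One of the vector fields $2y\partial_{x_i}+(\partial_{x_i}\beta)\partial_y$ on the affine cone over $X$ is not tangent to the cone over $G$. Applying it to $g$, we get a divisor $G'\not\supset G$ of degree $m+n-1<2m$ such that $\ord_E(G')\ge\ord_E(G)-a(E,X)$ for all $E$. If $(X,\frac{4}{3m}G)$ is not log canonical at a point $x$, then the threshold of the ideal of $G\cap G'$ at $x$ is less than $(3m/4-1)^{-1}$. Restricting to a general surface through $x$ and using \cite[Theorem~3.1]{Co00}, we get
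$$
\mult_x(G\cdot G')>4(3m/4-1)^2>2m^2.
$$
So the claim follows from Lemma~\ref{lemma:multiplicity}.

Write $D=d_1D_1+d_2D_2$, where $D_1$ and $D_2$ have degree $1$, the components of $D_1$ have degree less than $n$, and those of $D_2$ have degree at least $n$. The threshold of $D_1$ is at least $1$ by Lemma~\ref{lemma:multiplicity}, and that of $D_2$ is at least $4/3$. If $d_2\ge\delta/2$, we are done by convexity.

Suppose that $d_2<\delta/2$. Then $D_1=\pi^*D_0$, where $D_0$ has degree $1$ and coefficients at most $1-\delta/2$. The pair $(\P^n,B+D_0)$ is log canonical outside a finite set by inversion of adjunction and \cite[Proposition~5]{Pu02}. The pair $(\P^n,(1+\delta/2)D_0)$ is log canonical. Indeed, otherwise we can restrict it to a general plane through a bad point and add a general line, which contradicts the connectedness of the non-klt locus. Taking the average of these two pairs, we see that the threshold of $D_1$ is at least $1+\delta/4$, and we are done again.
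\end{proof}

The proof of the next lemma follows \cite{Zh20}.

\begin{lemma}
\label{lemma:Nadel}
Fix $0<\lambda<1$, and suppose that $n$ is large in terms of $\lambda$. Let $D$ be an effective $\Q$-divisor of degree at most $2$ such that $(X,D)$ is log canonical outside a subset of dimension at most $2$. Then $a(E,X,\lambda D)\ge 1$ for every $E$ whose center has dimension at most $2$.
\end{lemma}

\begin{proof}
Suppose that $a(E,X,\lambda D)<1$. Let $x$ be a general point of the center of $E$, and let $X'$ be the intersection of three general members of $|H|$ through $x$. Put $D'=D\vert_{X'}$ and $N=n-3$. Then $X'$ is smooth, the pair $(X',D')$ is log canonical outside a finite set, and $(X',\lambda D')$ is not log canonical at $x$ by inversion of adjunction.

Put $\mu=(1+\lambda)/2$ and $\J=\J(\mu D')$. Since $K_{X'}\sim 2H$, Nadel vanishing shows that the colength of $\J$ is at most $h^0(\O_{X'}(5H))=\binom{N+5}{5}$. On the other hand, there is a divisor $F$ over $x$ with $\lambda\,\ord_F(D')>a(F,X')$, so that $\ord_F(\J)>c\,a(F,X')$ for $c=\mu/\lambda-1$. Thus the threshold of $\J$ at $x$ is less than $1/c$. The same holds for an initial monomial ideal of $\J$, which has the same colength at $x$. Hence there are weights $w_1,\ldots,w_N>0$ with sum $1$ such that all monomials in the initial ideal have weight greater than $c$. At least a half of the weights do not exceed $2/N$. If $N>12/c$, then no monomial of degree $6$ in the corresponding variables belongs to the ideal. This gives $\binom{\lfloor N/2\rfloor}{6}\le\binom{N+5}{5}$, which fails for large $N$.
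\end{proof}

Lemmas~\ref{lemma:multiplicity}, \ref{lemma:gap} and~\ref{lemma:Nadel} give the following

\begin{corollary}
\label{corollary:thresholds}
Fix $\eta>0$, and suppose that $n$ is large in terms of $\delta$ and $\eta$. Let $D$ be an effective $\Q$-divisor on $X$ of degree $1$. Then $(X,D/(1+\eta))$ is log canonical. If the coefficients of $D$ are at most $1-\delta$, then $(X,D)$ is canonical, and $(X,(1+\delta/32)D)$ is Kawamata log terminal.
\end{corollary}

\section{Sheaves and Fano fibrations}
\label{section:sheaves}

Put $T=X\times\P^j$, where $0\le j\le k$, and let $A$ be the divisor of bidegree $(1,1)$ on $T$. By a \emph{test curve} we mean a general curve of the form $\pi^{-1}(\ell)\times\{p\}$ or $\{x\}\times\ell$, where $\ell$ is a line.

\begin{lemma}
\label{lemma:sheaves}
Let $\E$ be a weakly positive reflexive sheaf on $T$ whose rank and first Chern class are bounded. Then $\E(cA)$ is generically generated by global sections for a bounded $c$.
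\end{lemma}

\begin{proof}
Suppose first that $T=X$. Put $\mathcal{F}=(\E\otimes\sigma^*\E^{\vee})^{\vee\vee}$. Since $\E^{\vee}\otimes\det\E$ is an exterior power of~$\E$, a bounded twist of $\mathcal{F}$ is weakly positive. By Lemma~\ref{lemma:adjoint}, there is an adjoint subsheaf $J\subset\mathcal{F}(c_1)$ of full rank with bounded $c_1$. The degree of $J$ is non-negative. So there is a non-zero form $g$ of bounded degree $c_2$ such that $g\mathcal{F}(c_1-c_2)\subset J^{\vee\vee}$.

Since $\sigma$ fixes $R$ pointwise and $\E$ is locally free in codimension two, the trace defines a map $J\to\O_R(c_1)$. The obstruction to lifting it to $\O_X(c_1)$ lies in
$$
\mathrm{Ext}^1\big(J,\O_X(c_1-n)\big)\cong H^{n-1}\big(X,J(K_X+(n-c_1)H)\big)^{\vee},
$$
which vanishes by \eqref{equation:vanishing}. Multiplying a lift by $g$, we get a map $\E\to\sigma^*\E(c_2)$ that equals $g\cdot\mathrm{id}$ along $R$. We view it as a map $s\mapsto s^{\dagger}$ from $\pi_*\E$ to $\pi_*\E(c_2)$. It satisfies $(ys)^{\dagger}=-ys^{\dagger}$, and $gs-s^{\dagger}$ is divisible by $y$. Hence the formula $\psi(s)=(gs-s^{\dagger})/y$ defines an $\O_{\P^n}$-linear map
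$$
\psi\colon\pi_*\E\to\pi_*\E(c_2-n).
$$
One has $\psi(ys)+y\psi(s)=2gs$. So the image of $\psi$ spans the generic fibre of $\E$ over $\K(X)$.

Now take an adjoint subsheaf $J'\subset\E(c_3)$ of full rank with bounded $c_3$. The sheaf $\pi_*J'(n)$ is $0$-regular by \eqref{equation:vanishing}, so it is globally generated. Applying $\psi$ to its sections, we see that $\E(c_2+c_3)$ is generically generated.

Suppose now that $j>0$. Take an adjoint subsheaf $J\subset\E'=\E(c_4A)$ of full rank with bounded $c_4$, and let $\mathcal{G}$ be its direct image on $X$. Then $\mathcal{G}$ is adjoint, and it generates $J$ on the generic fibre $\P^j$ by \eqref{equation:vanishing} and regularity. The restrictions of $\E'$ to test curves are nef of bounded degree. So the sections of $\E'$ on a general fibre $\P^j$ vanish to a bounded order at a general point, which bounds the rank of $\mathcal{G}$. The restriction of $\mathcal{G}$ to $\pi^{-1}(\ell)$ embeds into a direct sum of restrictions of $\E'$ to test curves, which bounds its degree. It remains to apply the previous case to $\mathcal{G}$.
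\end{proof}

We apply this to anticanonical direct images. Bounding their slopes in terms of log canonical thresholds of the fibres is a known device (cf. \cite{CP21}).

\begin{lemma}
\label{lemma:fibrations}
Let $g\colon V\to T^{\circ}$ be as in Theorem~\ref{theorem:weak-positivity}. Suppose that its generic fibre $G$ is a Fano variety of dimension $l\le k$ with a bounded number of geometric components. Let $\Delta$ be an effective $\Q$-divisor such that $(G,\Delta\vert_G)$ is $\delta$-log canonical and $K_{V/T}+\Delta\sim_{\Q}c\,g^*A$ for a bounded positive integer $c$. Then the following hold.
\begin{itemize}
\item[(1)] There are bounded $m$ and $c'$ such that $-mK_G$ is very ample and the sections of $L=-mK_{V/T}+c'g^*A$ span $H^0(G,-mK_G)$.
\item[(2)] There is a finite cover $Y\to T\times\P^l$ whose generic fibre over $T$ is $G$. Its function field is generated by a root of a monic polynomial of bounded degree, whose coefficients are forms of bounded multidegree on $\P^n\times\P^j\times\P^l$.
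\item[(3)] There is an effective $\Q$-divisor $\Xi$ on $Y$ with $\Xi\vert_G=\Delta\vert_G$ that is $\Q$-linearly equivalent to the pull-back of a class of bounded multidegree.
\end{itemize}
\end{lemma}

\begin{proof}
Take $m$ and $\epsilon$ as in Theorem~\ref{theorem:BAB}, and put $q=m/\epsilon$. Let $c'\ge(q+m)c$ be bounded. Since
$$
q\big(K_{V/T}+(1+\epsilon)\Delta\big)\sim_{\Q}-mK_{V/T}+(q+m)c\,g^*A,
$$
the sheaf $g_*\O_V(L)$ is weakly positive. Its rank is bounded.

Let $V_C$ be a component of the preimage of a test curve $C$, and let $F$ be a fibre of $V_C\to C$. Suppose that $L-bF\sim_{\Q}mM$ on $V_C$ for an effective $M$. Then $(1-\epsilon)\Delta+\epsilon M$ is Kawamata log terminal on the generic fibre, and $K_{V_C/C}+(1-\epsilon)\Delta+\epsilon M$ is the pull-back of a divisor on $C$. This divisor has non-negative degree by Theorem~\ref{theorem:weak-positivity}, which bounds $b$ from above. Consequently, the volume of $L\vert_{V_C}$ and the maximal slope of $g_*\O_V(L)\vert_C$ are bounded. Now Lemma~\ref{lemma:sheaves} gives (1) after a bounded increase of $c'$.

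Take general sections $u_0,\ldots,u_{l+1}$ of $L$. The first $l+1$ of them define a finite map of bounded degree from $G$ to $\P^l$. Let $Y$ be the normalization of $T\times\P^l$ in $\K(V)$, and let $M$ now be the pull-back of $\O_{\P^l}(1)$. A section $s$ of $tL$ gives a rational section of $tM$ on $Y$, whose polar divisor $E$ is vertical over $T$. Let $M'$ be the moving part of the linear system spanned by $s$ and the monomials of degree $t$ in $u_0,\ldots,u_l$, taken on a model where it is free. Over a test curve $C$ we have
$$
t^l\,E\cdot M^l\le M'\cdot(tM)^l\le(M')^{l+1}\le t^{l+1}\,\mathrm{vol}\big(L\vert_{g^{-1}(C)}\big).
$$
So $s$ becomes regular on $Y$ after multiplication by a form on $T$ whose bidegree is at most a bounded multiple of $t$.

We get (3) by applying this to a section whose divisor is $tm\Delta$ plus a vertical divisor. Applying it to $u_{l+1}$, we get a generator of $\K(V)$ whose characteristic polynomial has coefficients of bounded multidegree on $T\times\P^l$. These coefficients do not involve $y$, because $n$ is large. This proves (2).
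\end{proof}

\section{Lifting the involution}
\label{section:involution}

Let $Z$ be a $\Q$-factorial variety of Fano type with a rationally connected fibration $Z\dasharrow X$.

\begin{definition}
\label{definition:symmetric}
We say that $Z$ is \emph{symmetric} if
\begin{itemize}
\item $\sigma$ lifts to a biregular involution of $Z$ that acts trivially on $\mathrm{Cl}(Z)\otimes\Q$;
\item no prime divisor on $Z$ is mapped to a subset of codimension at least two in $X$;
\item the equation $\beta=0$ defines a reduced divisor $\bar{B}$ on $\bar{Z}=Z/\sigma$.
\end{itemize}
\end{definition}

Let $\HH$ be the mobile linear system that defines the map $\bar{Z}\dasharrow\P^n$. If $Z$ is symmetric, then $\bar{B}\sim 2n\HH$, and $K_Z$ is the pull-back of $K_{\bar{Z}}+\bar{B}/2$. Any $\Q$-factorial birational contraction of a symmetric variety is symmetric. Indeed, every exceptional divisor is the only effective divisor in its class, so it is $\sigma$-invariant.

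\begin{lemma}
\label{lemma:symmetric}
Suppose that $Z$ is symmetric. Then the base locus of $\HH$ has codimension at least $n+1$. If $Z$ is terminal, then $Z\dasharrow X$ is a morphism. If $Z\to S$ is a Mori fibre space, then it is of type $(\mathbf{I})$ or $(\mathbf{II})$.
\end{lemma}

\begin{proof}
The pair $(\bar{Z},\bar{B}/2)$ is Kawamata log terminal, and $\ord_E(\bar{B})\ge 2n\,\ord_E(\HH)$ for all $E$. So $(\bar{Z},n\HH)$ is Kawamata log terminal, and the first assertion follows from \cite[Theorem~18.22]{Ko92}.

Suppose that the base locus is not empty. Take general $H_1,\ldots,H_n\in\HH$. The pair $(\bar{Z},\sum H_i)$ is divisorially log terminal. So the components of $H_1\cap\ldots\cap H_n$ are normal and carry an effective different. The base locus cuts out a divisor on one of them. Computing its coefficient in the different on a log resolution, we find an exceptional divisor $E$ that dominates $\P^n$ and satisfies $a(E,\bar{Z},n\HH)\le 1$. Since $E$ dominates $\P^n$, we have $\ord_E(\bar{B})=2n\,\ord_E(\HH)$, and the double cover is unramified along $E$. Thus $Z$ is not terminal.

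Finally, let $Z\to S$ be a Mori fibre space that is not of type $(\mathbf{I})$. Then its general fibre $\Phi$ is finite over $X$. The preimage of $R$ dominates $S$ and is fixed pointwise, so $\sigma$ preserves $\Phi$. The divisor $-K_{\bar{\Phi}}-n\HH$ is ample on $\bar{\Phi}=\Phi/\sigma$. By Kawamata--Viehweg vanishing, the polynomial $\chi(\O_{\bar{\Phi}}(t\HH))$ vanishes at $t=-1,\ldots,-n$ and equals $1$ at $t=0$. Since $\dim\bar{\Phi}\le n$, it equals $\binom{t+n}{n}$. So $\bar{\Phi}\to\P^n$ is finite of degree one, and $\Phi\to X$ is an isomorphism.
\end{proof}

The rest of this section is devoted to the following result.

\begin{theorem}
\label{theorem:lifting}
In the notation of Lemma~\ref{lemma:base}, suppose that $\dim Z\le n+k$, and that there is a rationally connected fibration $S\dasharrow X$ for which $Z_S$ is symmetric. Then $Z$ is symmetric.
\end{theorem}

Note that $S$ is symmetric, and $Z_S\to X$ is a morphism by Lemma~\ref{lemma:symmetric}. Let $G$ be the generic fibre of $V\to S$. Let $\Pi\subset\P^n$ be a general plane. The \emph{slice} of a variety or a divisor that is mapped to $\P^n$ is the proper preimage of $\Pi$ in it, taken over the algebraic closure of $\K$. We mark slices by the subscript~$\Pi$. Unlike the varieties themselves, their slices have bounded dimension.

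\begin{lemma}
\label{lemma:slice}
The variety $\bar{S}_{\Pi}$ and its map to $\Pi$ are bounded. There is a bounded resolution $\bar{U}\to\bar{S}_{\Pi}$ on which all prime divisors of $\bar{Z}_{S,\Pi}$ appear.
\end{lemma}

\begin{proof}
The divisor $(\Delta_S+\sigma\Delta_S)/2$ is the pull-back of a big divisor $\bar{\Delta}$ on $\bar{Z}_S$. The pair $(\bar{Z}_S,\bar{\Delta}+\bar{B}/2)$ is $\delta'/2$-log canonical, and its log canonical class is $\Q$-linearly trivial. Replace $\bar{B}/2$ by the $n-2$ members of $\HH$ that cut out the slice and a general $\Q$-divisor equivalent to $2\HH$. By adjunction, Theorem~\ref{theorem:BAB} applies to $\bar{Z}_{S,\Pi}$ and to all its birational contractions. So $\bar{S}_{\Pi}$ is bounded. The degree of $\HH$ on it is bounded as well, since $-K_{\bar{S}_{\Pi}}-2\HH$ is big.

The anticanonical model $Y'$ of $\bar{Z}_{S,\Pi}$ is a bounded $\delta'/2$-log canonical Fano variety. The map $\bar{S}_{\Pi}\dasharrow Y'$ is given by a subsystem of a bounded multiple of the anticanonical class, so it is bounded. Every prime divisor on $\bar{Z}_{S,\Pi}$ has log discrepancy at most $1$ over $Y'$. All such divisors appear after a bounded number of blow ups of strata on a bounded log resolution of $Y'$.
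\end{proof}

\begin{lemma}
\label{lemma:birational-lift}
Put $j=\dim S-n$ and $T=X\times\P^j$. There is a $\sigma$-equivariant generically finite map $S\dasharrow T$, whose quotient by $\sigma$ has a bounded slice, such that the conclusions of Lemma~\ref{lemma:fibrations} hold for $(G,\Delta\vert_G)$. The involution of $S$ lifts to an automorphism of the scheme $G$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:fibrations}(1) to the relative anticanonical model of $Z_S$ over $X$. We get $j+1$ sections of $-mK_S+cH$, with bounded $m$ and $c$, that define a generically finite map $S\dasharrow T$. They are $\sigma$-invariant. Indeed, an anti-invariant section is divisible by $y$, and the quotient has negative degree on $\bar{S}_{\Pi}$ by Lemma~\ref{lemma:slice}. The same lemma shows that the slice of the quotient map is bounded.

Let $S'$ be the normalization of $T$ in $\K(S)$. Take a sufficiently high log resolution of $(V,\Delta)$ that maps to $S'$. Let $\Gamma$ be the positive part of the crepant boundary on it, slightly increased along the horizontal divisors that are exceptional over $V$. Let $V'$ be a minimal model of this pair over $S'$. Its generic fibre is $G$, because $G$ is $\Q$-factorial of Picard rank one. The divisor $K_{V'}+\Gamma$ is equivalent to the negative part of the crepant boundary, which is vertical and relatively nef. So over the points of codimension one it is the pull-back of an effective divisor $\sum\tau_DD$ on $S'$. For every divisor $P$ on the resolution that lies over $D$, we have
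$$
\tau_D\,e(P)\le\max\big\{a(P,V,\Delta)-1,\,0\big\}.
$$
Hence $\tau_D=0$ if $D$ is a divisor on $S$, and $\tau_D\le a(D,S)$ in general by Theorem~\ref{theorem:adjunction}. The divisors on $S'$ that are exceptional over $S$ have bounded total degree and bounded log discrepancies, as one sees on the slices. So we can add an effective vertical divisor to $\Gamma$ and apply Lemma~\ref{lemma:fibrations} to $V'\to T$.

By Lemma~\ref{lemma:fibrations}(2), the involution of $T\times\P^l$ lifts to $Y$, and hence to $G$. It preserves $\K(S)$, which is the algebraic closure of $\K(T)$ in $\K(V)$. We now have two lifts of $\sigma$ to $S'$. Both quotients are covers of $\P^n\times\P^j$ whose branch divisors have bounded degree, so they are unramified along $B\times\P^j$. Thus both lifts fix the preimage of $R\times\P^j$ pointwise, and $S'\to T$ is \'etale at its general point. Therefore the two lifts coincide.
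\end{proof}

We may assume that $\bar{U}$ maps to $\Pi\times\P^j$. Let $\bar{W}\to\bar{Y}_{\Pi}$ be a bounded resolution with a morphism $h\colon\bar{W}\to\bar{U}$. Let $W$ and $U$ be the fibre products of $\bar{W}$ and $\bar{U}$ with $X_{\Pi}$ over $\Pi$. The curve $B\cap\Pi$ has degree $2n$, so a bounded morphism from a smooth variety to $\Pi$ is smooth over its generic point. Hence $W$ and $U$ are smooth outside the preimage of a finite subset of $\Pi$.

Let $\Delta_W$ be the crepant transform of the slice of $\Delta$, and write $a(P)=a(P,W,\Delta_W)$. All these numbers are at least $\delta$. Let $K'$ be the closure in $\bar{W}$ of the relative canonical divisor of $\bar{W}\to\bar{Y}_{\Pi}$ on the generic fibre of $h$. It is bounded, and it is effective because $G$ is terminal. We use the same letters for divisors and their pull-backs. The horizontal parts of $\Delta_W$ and $\Xi-K'$ are equal.

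From now on, let $P$ be a component of the slice of a prime divisor on $Z$, where $\Pi$ is general with respect to this divisor. Then $a(P)\le 1$. By Lemmas~\ref{lemma:base} and~\ref{lemma:slice}, either $P$ is horizontal over $U$, or it lies over a divisor $D$ on $U$ with bounded multiplicity $e$. In the first case put $e=0$. The image of $P$ in $\Pi$ is not a point, since $Z_S$ is symmetric.

\begin{lemma}
\label{lemma:discrepancy}
The number $a(P,W)$ is bounded.
\end{lemma}

\begin{proof}
The vertical coefficients of $\Delta_W$ are less than $1$, so that
\begin{equation}
\label{equation:first}
a(P,W)-\ord_P(\Xi-K')\le 1+e.
\end{equation}
Take $\epsilon$ as in Theorem~\ref{theorem:BAB}. We claim that there is a bounded $c$ such that
\begin{equation}
\label{equation:second}
\ord_P\big((1+\epsilon)\Xi-K'\big)-a(P,W)\le ce.
\end{equation}
The sum of these two inequalities bounds $\ord_P(\Xi)$, and then \eqref{equation:first} bounds $a(P,W)$.

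If $P$ is horizontal, then \eqref{equation:second} holds because $(G,(1+\epsilon)\Delta\vert_G)$ is Kawamata log terminal. Otherwise put $N=\lceil K'\rceil$ and $\Phi=(1+\epsilon)\Xi+N-K'$. For the same reason, $\J(\Phi)$ contains $\O(-N)$ on the generic fibre of $h$. Choose a bounded ample divisor $L$ on $\bar{W}$ such that $K_{\bar{W}/\bar{U}}+L-N$ is free and the class of $L-\Phi$ is the pull-back of an ample class. This is possible by Lemma~\ref{lemma:fibrations}(3).

Let $\bar{C}\subset\bar{U}$ be a general curve section, let $C$ be the normalization of its preimage in $U$, and let $W_C$ be a resolution of $\bar{W}\times_{\bar{U}}C$ that does not change it over the points of $D$. The sheaf
$$
\mathcal{G}=h_*\big(\O(K_{W_C/C}+L)\otimes\J(\Phi\vert_{W_C})\big)
$$
is adjoint, so it is nef. It is a subsheaf of the pull-back of $h_*\O(K_{\bar{W}/\bar{U}}+L)\vert_{\bar{C}}$, which is nef of bounded degree. Hence the colength $c$ of $\mathcal{G}$ in its saturation is bounded. The sections of $K_{\bar{W}/\bar{U}}+L-N$ belong to this saturation. Therefore $\J(\Phi\vert_{W_C})$ contains $\O(-N-c\,h^*D)$ over the points of $D$. This implies \eqref{equation:second}.
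\end{proof}

Let $\Theta$ be the norm of $\Xi$ on $\bar{W}$, so that $\Theta=\Xi+\sigma\Xi$ on $W$. It has bounded degree. By Lemma~\ref{lemma:discrepancy}, there is a bounded integer $t$ such that the log discrepancy of the valuation $\ord_P$ on $\bar{W}$, which is $a(P,W)+\ord_P(R)$, is less than $t\delta/4$ for all our $P$. By Nadel vanishing and regularity, a bounded twist of $\J(t\Theta)$ is globally generated. Thus this ideal is bounded.

So we can find a bounded log resolution $\bar{W}'\to\bar{W}$ of $\J(t\Theta)$, a bounded simple normal crossing divisor $\Sigma$ on $\bar{W}'$, and a bounded reduced divisor $\Lambda$ on $\bar{U}$ such that
\begin{itemize}
\item $\Sigma$ contains the divisor of $\J(t\Theta)$, the divisors exceptional over $\bar{Y}_{\Pi}$, and the preimage of $\Lambda$;
\item the pair $(\bar{W}',\Sigma)$ is log smooth over $\bar{U}\setminus\Lambda$;
\item $\Lambda$ contains the divisors exceptional over $\bar{S}_{\Pi}$, and the images of the slices of those divisors on $S$ that have coefficient at least $\delta/2$ in the discriminant of $(V,\Delta)$.
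\end{itemize}
The divisors in the last item have bounded total degree, since $-K_S-\BB$ is pseudoeffective. Let $W'$ be the double cover of $\bar{W}'$. If $D$ is not mapped into $\Lambda$, we denote its preimage in $W'$ by $\Phi_D$. This is a prime divisor over the generic point of $D$.

\begin{lemma}
\label{lemma:trichotomy}
One of the following cases holds:
\begin{itemize}
\item[$(\mathbf{A})$] $P$ is horizontal and is not exceptional over $Y_{\Pi}$;
\item[$(\mathbf{B})$] $P$ lies over a divisor $D$ that is not mapped into $\Lambda$, and $P=\Phi_D$;
\item[$(\mathbf{C})$] $P$ is horizontal or is mapped into $\Lambda$, and $\sigma P=P$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $v=\ord_P$. Let $\Xi^{\circ}$ be the part of $\Delta_{W'}$ formed by the horizontal components that are not contained in $\Sigma$. Then $0\le\Xi^{\circ}\le\Theta$. By the subadditivity of multiplier ideals, the divisor of $\J(t\Theta)$ on $\bar{W}'$ does not exceed $t\Theta$. It is supported on $\Sigma$, so that
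$$
t\,v(\Xi^{\circ})\le v(t\Theta)-v\big(\J(t\Theta)\big)<t\delta/4.
$$

Suppose that $P$ lies over a divisor $D$ that is not mapped into $\Lambda$. Near the generic point of the center of $P$, the divisor $\Delta_{W'}-\Xi^{\circ}$ is supported on the simple normal crossing divisor $\Sigma+\Phi_D$. Also $a(\Phi_D)>1-\delta/2$ by the choice of $\Lambda$. Hence
$$
1\ge a(P)>(1-\delta/2)\,v(\Phi_D)+\delta\,v(\Sigma)+a(P,W',\Sigma+\Phi_D)-\delta/4.
$$
Here $v(\Phi_D)$ is a positive integer, while $v(\Sigma)$ and $a(P,W',\Sigma+\Phi_D)$ are non-negative integers. So the last two numbers vanish, and $P=\Phi_D$.

In the remaining cases we get $1>\delta\,v(\Sigma)+a(P,W',\Sigma)-\delta/4$ in the same way. If $v(\Sigma)=0$, then $a(P,W')=1$, which gives $(\mathbf{A})$. If $v(\Sigma)>0$, then $a(P,W',\Sigma)=0$. Thus $v$ restricts to a monomial valuation along a stratum $\Gamma$ of $\Sigma$ on $\bar{W}'$. Its residue field is purely transcendental over the function field of $\Gamma$. To prove that $\sigma P=P$, it remains to show that $\beta$ is not a square on $\Gamma$.

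The variety $\Gamma$ is bounded. Its image in $\Pi$ is either $\Pi$ itself, or the slice of an irreducible hypersurface $D_0\subset\P^n$ of bounded degree, and $\Gamma$ is smooth over the image outside a subset of bounded degree. In the first case $\beta$ has a simple zero along an irreducible curve of degree $2n$. In the second case $D_0\cap B$ is reduced, because the homogeneous coordinate ring of $B$ is factorial and $\deg D_0<2n$. So $\beta$ has at least $2n$ simple zeros on $D_0\cap\Pi$. In both cases $\beta$ has a simple zero on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:lifting}]
Let us show that $\sigma$ maps prime divisors of $V$ to prime divisors of~$V$. For the horizontal ones this follows from Lemma~\ref{lemma:birational-lift}. Any other prime divisor is the preimage of a prime divisor $D\subset S$. By Lemma~\ref{lemma:trichotomy}, applied to the preimages of $D$ and $\sigma D$, it is either invariant or mapped to the preimage of $\sigma D$.

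Now take a prime divisor on $Z$ that is exceptional over $V$. The case $(\mathbf{A})$ is impossible for its slice, since $V$ and $Y$ have the same generic fibre $G$. The case $(\mathbf{B})$ is impossible too, since $\Phi_D$ already comes from a divisor on $V$. So this divisor is $\sigma$-invariant.

Thus $\sigma$ is an isomorphism in codimension one on $Z$. The group $\mathrm{Cl}(Z)\otimes\Q$ is spanned by $K_Z$, the exceptional divisors and the classes from $S$. So $\sigma$ acts trivially on it, and hence is biregular. The second condition of Definition~\ref{definition:symmetric} is inherited from $Z_S$. Finally, no component of $\Lambda$ is mapped onto $B\cap\Pi$. So a divisor on $Z$ that is mapped onto $R$ falls under the case $(\mathbf{B})$, and $\beta$ has a simple zero along its image in $\bar{Z}$.
\end{proof}

\section{Fibrations with constant generic fibre}
\label{section:constant}

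In this section we prove the following result.

\begin{theorem}
\label{theorem:constant}
Let $(Z,\Delta)$ be a $\delta$-pair of dimension at most $n+k$. Let $Z\dasharrow V$ be a birational contraction, and let $V\to S$ be a Mori fibre space with generic fibre $X_{\K(S)}$. Then the induced map $Z\dasharrow X\times S$ is a birational contraction.
\end{theorem}

Suppose that this is false. Then there is a prime divisor $D_0\subset S$ such that $X\times D_0$ is not a divisor on $Z$. After perturbing $\Delta$ and halving $\delta$, we may assume that $\Delta$ contains the divisor $P_0\subset V$ that lies over $D_0$.

Let $S'\to S$ be a sufficiently high resolution. The crepant transform of $\Delta$ on $X\times S'$ is the sum of an effective horizontal divisor $\Delta^h$ and the pull-back of a divisor $b=\sum b_DD$ on $S'$. We have $b_D\le 1-\delta$ and $b_{D_0}<0$. Write $\Delta^h\sim_{\Q}H+\tau$, where $\tau$ is a pseudoeffective class on $S'$. For a divisor $P$ that lies over a prime divisor $D\subset S'$, put $a^{\circ}(P)=a(P,X\times S')-e(P)$. Put
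\begin{gather*}
\ell_D=\sup\left\{\frac{\ord_P(\Delta^h)-a^{\circ}(P)}{e(P)}\right\},\qquad
L_D=\sup\left\{\frac{a^{\circ}(P)}{e(P)}\ \Big\vert\ \ord_P(\Delta^h)\ge a^{\circ}(P)\right\},
\end{gather*}
where $P$ runs over the divisors lying over $D$. Put $\ell=\sum\ell_DD$. The discriminant and the moduli part of $(V,\Delta)$ on $S'$ are $\BB=b+\ell$ and $\MM=\tau-\ell$. By Corollary~\ref{corollary:thresholds} and inversion of adjunction, we have $\ord_P(\Delta^h)\le(1+\eta)a^{\circ}(P)$. Hence
\begin{equation}
\label{equation:loss}
0\le\ell_D\le\eta L_D,
\end{equation}
where $\eta>0$ can be made as small as we wish by increasing $n$.

\begin{lemma}
\label{lemma:twisting}
There is a bounded $c$ such that $c\tau-\sum L_DD$ is pseudoeffective, where the sum is taken over any finite set of prime divisors.
\end{lemma}

\begin{proof}
The classes $\tau$ and $\sum L_DD$ are compatible with finite base changes. So we may assume that $(X\times S',\Delta^h)$ has a log resolution $W$ that is semistable over the generic points of the chosen divisors. Put $\epsilon=\delta/32$. Let $\Gamma$ be the positive horizontal part of the crepant transform of $(1+\epsilon)\Delta^h$ on $W$. Its coefficients are less than $1$ by Corollary~\ref{corollary:thresholds}.

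Let $A$ be a small ample $\Q$-divisor on $S'$. By Theorem~\ref{theorem:weak-positivity}, a multiple of $K_{W/S'}+\Gamma+A$ has no base points on the generic fibre. Let $M$ be the image in $X\times S'$ of an average of many general effective $\Q$-divisors in this class. Then $M\sim_{\Q}\epsilon H+(1+\epsilon)\tau+A$. Let $P$ lie over a chosen divisor $D$ and satisfy $\ord_P(\Delta^h)\ge a^{\circ}(P)$. Since $a(P,W,\Gamma)\ge e(P)$ by semistability, we have
$$
\ord_P(M)\ge(1+\epsilon)\,\ord_P(\Delta^h)-a^{\circ}(P)\ge\epsilon\,a^{\circ}(P).
$$

The divisor $\Theta=\frac{3}{\epsilon}\pi_*M$ on $\P^n\times S'$ has degree $6$ and small multiplicities on the generic fibre. Add to it a general $\Q$-divisor of degree $n-5$ pulled back from $\P^n$, and apply Theorem~\ref{theorem:adjunction} to the projection to $S'$. We see that $\frac{6}{\epsilon}((1+\epsilon)\tau+A)-\BB'$ is pseudoeffective, where $\BB'\ge 0$ is the discriminant of this pair. The divisor $R\times S'+X\times D$ has simple normal crossings over the generic point of $D$, so $\ord_P(R)\le a^{\circ}(P)$. Therefore
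$$
e(P)\,\BB'_D\ge\ord_P(\Theta)-a^{\circ}(P)-\ord_P(R)\ge a^{\circ}(P).
$$
Thus $\BB'_D\ge L_D$. It remains to let $A$ tend to zero.
\end{proof}

We may assume that $\eta c\le 1/2$. Then $2\MM-\tau$ is pseudoeffective by \eqref{equation:loss}. So $2c\MM-L_DD$ is pseudoeffective for every $D$. By Theorem~\ref{theorem:BAB}, there is a bounded number $L_0$ such that $-2cK_G-L_0E$ is never pseudoeffective for a non-zero effective integral divisor $E$ on a $\delta/2$-log canonical Fano variety $G$ of dimension at most $k$. We may assume that $\eta L_0<\delta/2$ and $n\ge L_0+2$.

\begin{lemma}
\label{lemma:large}
One has $L_{D_0}\ge L_0$.
\end{lemma}

\begin{proof}
Suppose that $L_{D_0}<L_0$. Since $P_0$ is a divisor on $V$, we have
$$
1\ge a^{\circ}(P_0)-\ord_{P_0}(\Delta^h)+(1-b_{D_0})\,e(P_0).
$$
As $b_{D_0}<0$, this gives $\ord_{P_0}(\Delta^h)>a^{\circ}(P_0)$. It also gives $1\ge(1-\ell_{D_0})e(P_0)$, so $e(P_0)=1$ by \eqref{equation:loss}. Hence $a(P_0,X\times S')<L_0+1$, and the center of $P_0$ in the fibre $X_{\K(D_0)}$ has dimension at least $2$. By Lemma~\ref{lemma:multiplicity} and inversion of adjunction, the pair $(X\times S',\Delta^h+X\times D_0)$ is log canonical at the generic point of this center. This contradicts $\ord_{P_0}(\Delta^h)>a^{\circ}(P_0)$.
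\end{proof}

Write $\BB=\BB_1+\Omega-E$, where the three divisors are effective and have no common components, $L_D<L_0$ for the components of $\BB_1$, and $L_D\ge L_0$ for the components of $\Omega$. The coefficients of $\BB_1$ are at most $1-\delta/2$ by \eqref{equation:loss}. The divisor $E$ is exceptional over $S$. The divisor $\Omega$ contains $D_0$ by Lemma~\ref{lemma:large}, because $\Delta$ contains $P_0$. Pushing forward to $S$, we see that
$$
K_{S'}+\BB_1+\MM\sim_{\Q}E-\Omega
$$
is not pseudoeffective.

Replace the nef divisor $\MM$ by a general ample $\Q$-divisor that is slightly larger, and run the Minimal Model Program. It ends with a fibration whose general fibre $G$ is a $\delta/2$-log canonical Fano variety, and $-(K_G+\BB_1+\MM)$ is ample on $G$. So some component $D$ of $\Omega$ restricts to a non-zero divisor on $G$. But $2c\MM-L_0D$ is pseudoeffective on $G$, and hence so is $-2cK_G-L_0D$. This contradicts the choice of $L_0$ and proves Theorem~\ref{theorem:constant}.

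\section{Proof of Theorem~\ref{theorem:main}}
\label{section:proof}

We prove Theorem~\ref{theorem:main} together with the first assertion of Corollary~\ref{corollary:fibrations} by induction on $k\ge 0$. So we assume that both hold for varieties of dimension less than $n+k$. We use repeatedly that a composition of rationally connected fibrations is a rationally connected fibration \cite{GHS}.

\begin{lemma}
\label{lemma:induction}
Let $Q$ be a rationally connected variety, and put $\K=\C(Q)$. Let $(Z,\Delta)$ be a $\delta$-pair over $\K$ with a rationally connected fibration $Z\dasharrow X_{\K}$, where $\dim Z+\dim Q\le n+k$. Suppose that $Z$ has a birational contraction to a Mori fibre space $V\to S$ of type $(\mathbf{I})$ or $(\mathbf{II})$. Then $Z$ is symmetric.
\end{lemma}

\begin{proof}
We use induction on $\dim Z$. It has at most $k$ steps, so that all the constants stay bounded. If $\dim Z=n$, then $V=X_{\K}$. Suppose that the contraction has an exceptional divisor. Perturbing $\Delta$ so that it contains this divisor, we get a non-canonical pair on $X_{\K}$ that contradicts Corollary~\ref{corollary:thresholds}. Hence $Z\cong X_{\K}$, and $Z$ is symmetric.

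Suppose that $\dim Z>n$. If $V\to S$ is of type $(\mathbf{II})$, then a small modification of $Z$ has a morphism to $X_{\K}$ by Theorem~\ref{theorem:constant}. Running the Minimal Model Program over $X_{\K}$, we get a Mori fibre space of type $(\mathbf{I})$. So we may assume that $V\to S$ is of type $(\mathbf{I})$, and that $Z\to V$ is a morphism.

Let $(Z_S,\Delta_S)$ be the pair from Lemma~\ref{lemma:base}. Extend $Z_S$ to a terminal $\Q$-factorial complex variety over $Q$, and run the Minimal Model Program over $Q$. The resulting Mori fibre space has dimension less than $n+k$, so it is of type $(\mathbf{I})$ or $(\mathbf{II})$. Thus $Z_S$ is symmetric by induction, and $Z$ is symmetric by Theorem~\ref{theorem:lifting}.
\end{proof}

Let $V\to S$ and $f$ be as in Theorem~\ref{theorem:main}. The variety $V$ is birational to a Mori fibre space of type $(\mathbf{I})$ or $(\mathbf{II})$. Namely, we take $X$ itself if $\dim V=n$, and run the Minimal Model Program over $X$ otherwise. By \cite{HM13}, this Mori fibre space is connected with $V\to S$ by a chain of Sarkisov links. So it is enough to consider one link from $V_1\to S_1$ to $V_2\to S_2$, where the former is of type $(\mathbf{I})$ or~$(\mathbf{II})$, and to prove the same for the latter.

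There are contractions $S_1\to Q$ and $S_2\to Q$ to the base $Q$ of the link. There is also a terminal $\Q$-factorial weak Fano variety $Z$ over $\K=\C(Q)$ that has birational contractions to the generic fibres of $V_1\to Q$ and $V_2\to Q$ (see \cite[Section~3 and Theorem~4.28]{BLZ}). A general effective $\Delta\sim_{\Q}-K_Z$ makes it a $\frac12$-pair.

If $f$ factors through $Q$, then $V_2\to S_2$ is of type $(\mathbf{I})$. Otherwise $Z\dasharrow X_{\K}$ is a rationally connected fibration. This is clear if $V_1\to S_1$ is of type $(\mathbf{II})$, and it follows from Corollary~\ref{corollary:fibrations} for $S_1$ if it is of type $(\mathbf{I})$. By Lemma~\ref{lemma:induction}, the variety $Z$ is symmetric. Hence so is the generic fibre of $V_2\to Q$, and $V_2\to S_2$ is of type $(\mathbf{I})$ or $(\mathbf{II})$ by Lemma~\ref{lemma:symmetric}. This proves Theorem~\ref{theorem:main} for the given $k$.

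\begin{proof}[Proof of Corollary~\ref{corollary:fibrations} and Theorem~\ref{theorem:non-rational}]
The first assertion is trivial if $V\dasharrow Q$ is birational. Otherwise we run the Minimal Model Program over $Q$, and so we may assume that there is a Mori fibre space $V\to S$ over $Q$. If it is of type $(\mathbf{II})$, then $V$ is birational to $X\times S$, and $V\dasharrow X\times Q$ is a rationally connected fibration. If it is of type $(\mathbf{I})$, we apply the inductive assumption to $S$. This completes the induction on $k$.

Suppose that $V$ is rational. Then we may assume that $V=(\P^1)^N$. Each of the $N$ projections $V\to(\P^1)^{N-1}$ is a Mori fibre space with one-dimensional fibres, so it is of type $(\mathbf{I})$. Thus $f$ is constant, which is absurd. Taking $V=X\times\P^k$, we get Theorem~\ref{theorem:non-rational}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:cancellation}]
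We may assume that $Y$ is smooth. The projection $X\times\P^k\to X$ gives a rationally connected fibration $f\colon Y\times(\P^1)^k\dasharrow X$. By Theorem~\ref{theorem:main}, it is constant along each factor $\P^1$. So it factors through a map $Y\dasharrow X$ with irreducible general fibre, and this map is birational because $\dim Y=n$.

Taking $Y=X$, we see that every birational selfmap of $X\times\P^k$ descends to $X$. This gives a split surjection $\mathrm{Bir}(X\times\P^k)\to\mathrm{Bir}(X)$ with kernel $\mathrm{Cr}_k(\C(X))$. Finally, one has $\mathrm{Bir}(X)=\mathrm{Aut}(X)$ by Theorem~\ref{theorem:rigid}.
\end{proof}

\end{document}
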